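\documentclass[letterpaper,10pt]{article}
\usepackage[letterpaper,left=1in,right=1in,top=1.5in,bottom=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Beyond Weibel's bound for klt varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Pic}{Pic}
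\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the top-degree cdh-motivic cohomology of an $n$-dimensional variety of klt type is finite in weights below $n$, and agrees with that of a resolution in all other weights. This settles, for projective varieties of klt type, the conjectures of Burke--Popa--Shen on the top-degree cohomology and the three lowest $K$-groups of rational singularities. It also extends the theorem of Krishna--Srinivas on zero-cycles to klt varieties of every dimension.
\end{abstract}

\section{Introduction}

A regular scheme has no negative $K$-groups, and on a singular scheme their range is limited by the dimension. Weibel \cite{Wei80} asked whether $K_{-i}(X)=0$ for $i>\dim X$. Kerz--Strunk--Tamme \cite{KST} proved this for Noetherian schemes, and Stapleton \cite{Sta} extended it to twisted $K$-theory.

For a complex variety $X$ of dimension $n$, the bound has a motivic refinement. The group $KH_{-i}(X)$ is assembled from the cdh-motivic cohomology groups $H^{i+2j}_\cdh(X,\ZZ(j))$ with $j\geq0$, and
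\[
H^a_\cdh(X,\ZZ(j))=0\qquad\text{for } a>n+j.
\]
The first groups not covered by this vanishing are those of degree $n+j$. On a smooth variety they are zero for $j<n$, and $j=n$ gives the Chow group of zero-cycles. On a singular variety they can be uncountable in weights below $n$, already for normal surfaces.

Burke--Popa--Shen \cite{BPS} conjecture that mild singularities improve Weibel's bound. If $X$ is projective with rational singularities, they predict that
\begin{itemize}
\item[(A)] $H^{n+j}_\cdh(X,\QQ(j))=0$ for all $j<n$;
\item[(B)] $K_{-n+2}(X)_\QQ\cong KH_{-n+2}(X)_\QQ\cong\gr^W_2H^n(X,\QQ)$ when $n\geq3$.
\end{itemize}
They prove (A) for $j\leq1$ and deduce that $K_{-n}(X)$ and $K_{-n+1}(X)$ are torsion. They prove (A) for $j=2$, and with it (B), when the singularities are isolated and of klt type. Outside special classes, such as quotient singularities, we know of no earlier result for $j\geq3$, or for $j=2$ with non-isolated singularities. We prove (A) for all varieties of klt type and in all weights, in a stronger integral form.

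\begin{theorem}\label{main}
Let $X$ be a quasi-projective complex variety of klt type and of dimension $n$. Let $f\colon Y\to X$ be a resolution.
\begin{enumerate}
\item For $0\leq j<n$, the group $H^{n+j}_\cdh(X,\ZZ(j))$ is finite. It is zero if $j=0$.
\item For $j\geq n$, the map $f^*\colon H^{n+j}_\cdh(X,\ZZ(j))\to H^{n+j}(Y,\ZZ(j))$ is an isomorphism.
\end{enumerate}
\end{theorem}

Combining this with the computations of \cite{BPS} in weights $0$ and $1$, we obtain (B).

\begin{theorem}\label{kgroups}
Let $X$ be a projective complex variety of klt type and of dimension $n\geq2$. Then $K_{-n}(X)=0$ and $K_{-n+1}(X)$ is finite. If $n\geq3$, then
\[
K_{-n+2}(X)_\QQ\cong KH_{-n+2}(X)_\QQ\cong\gr^W_2H^n(X,\QQ).
\]
\end{theorem}

In particular, all negative $K$-groups of a projective klt threefold are now known rationally.

The case $j=n$ of Theorem \ref{main} bears on an older problem: comparing the Levine--Weibel group $\CH_0^{LW}(X)$ of zero-cycles \cite{LW} with the Chow group of a resolution. Krishna--Srinivas \cite{KSr} proved that the two agree for a surface with rational singularities. In higher dimension there are descriptions in terms of infinitesimal neighborhoods of the exceptional divisor; see Morrow \cite{Mor}. For klt varieties the exceptional divisor turns out to contribute nothing.

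\begin{theorem}\label{cycles}
Let $X$ be a quasi-projective complex variety of klt type, and let $f\colon Y\to X$ be a resolution which is an isomorphism over the smooth locus $X_{\mathrm{sm}}$. A zero-cycle on $X_{\mathrm{sm}}$ that is rationally equivalent to zero on $Y$ has trivial class in $K_0(X)$. If $X$ is affine or projective, then $\CH_0^{LW}(X)\cong\CH_0(Y)$.
\end{theorem}

We do not treat rational singularities that are not of klt type. There (A) and (B) remain open; for threefolds with isolated singularities, \cite{BPS} derives them from Bloch's conjecture. Nor do we prove the further conjectures of \cite{BPS} on higher rational singularities.

Our starting point is the method of \cite{KS,KST,Sta}: kill a class by a projective birational morphism, complete the morphism to an abstract blow-up square, and induct on the dimension. In the range of Weibel's conjecture the exceptional divisor contributes nothing to the Mayer--Vietoris sequence. In our range it contributes its own top-degree cohomology. We therefore factor the birational morphism, using the minimal model program, into steps whose exceptional divisors are again of klt type. Induction then expresses their top-degree cohomology through zero-cycles, and we lift these to the ambient variety. For this to close up, one has to treat all weights together, including $j\geq n$.

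The minimal model program and rational connectedness are also the tools of \cite{BPS} in weight $2$. The idea of following an invariant through the steps of the program appears in de Fernex--Koll\'ar--Xu \cite{dFKX} for dual complexes, which is closely related to our weight $0$ case, and in Gongyo--Nakamura--Tanaka \cite{GNT} for Witt vector cohomology.

Section 2 collects properties of top-degree cohomology. In Section 3 we control it along a divisorial contraction. Section 4 contains the proofs of the three theorems and some examples showing their limits.

\textbf{Conventions:} A variety is an integral quasi-projective scheme over $\CC$. A resolution is a projective birational morphism from a smooth variety. A normal variety $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some effective $\QQ$-divisor $\Delta$. Such a variety has rational singularities \cite[Theorem 5.22]{KM}. A birational morphism is \emph{small} if its exceptional locus has codimension at least $2$. We write $K$ for non-connective $K$-theory and abbreviate $H^a_\cdh(X,\ZZ(j))$ to $H^a(X,j)$. We write $H^a_F(X,j)$ for cohomology with supports in a closed subset $F$.

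\section{Motivic cohomology in top degree}

Cdh-motivic cohomology was introduced by Friedlander, Suslin and Voevodsky to extend motivic cohomology to singular schemes. We use the following standard properties, for separated schemes of finite type over $\CC$; see \cite{FV,SV,MVW}.

\begin{itemize}
\item[(F1)] The groups $H^a(X,j)$ depend only on $X_{\mathrm{red}}$. They satisfy Zariski excision, and each abstract blow-up square gives a Mayer--Vietoris sequence.

\item[(F2)] $H^a(X,j)=0$ for $a>j+\dim X$. Indeed, $\ZZ(j)$ lies in degrees at most $j$, and the cdh cohomological dimension of $X$ is at most $\dim X$.

\item[(F3)] There are products $H^a_F(X,j)\otimes H^{a'}_{F'}(X,j')\to H^{a+a'}_{F\cap F'}(X,j+j')$. A section $s$ of a line bundle $L$, with zero set $V(s)$, has a class $[s]\in H^2_{V(s)}(X,1)$ whose image in $H^2(X,1)$ is $c_1(L)$. Products and these classes commute with arbitrary pullbacks.

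\item[(F4)] On a smooth variety $V$ of dimension $m$ we recover higher Chow groups, compatibly with products. In particular $H^{2j}_F(V,j)=\CH_{m-j}(F)$. By the Gersten resolution, $H^{m+j}(V,j)=0$ for $j<m$, and for $j\geq m$ the product
\[
K^M_{j-m}(\CC)\otimes\CH_0(V)\longrightarrow H^{m+j}(V,j)
\]
is surjective. Here we identify $K^M_i(\CC)$ with $H^i(\Spec\CC,i)$.
\end{itemize}

For a variety $X$ of dimension $n$, put
\[
T_j(X):=H^{n+j}(X,j).
\]

\begin{lemma}\label{sequence}
Let $\pi\colon X'\to X$ be a projective birational morphism of normal varieties of dimension $n$, with exceptional locus $E$. There is an exact sequence
\[
H^{n+j-1}(X',j)\to H^{n+j-1}(E,j)\to T_j(X)\xrightarrow{\pi^*}T_j(X')\to0.
\]
The map $\pi^*$ is an isomorphism if $\pi$ is small, or if $X$ and $X'$ are both smooth.
\end{lemma}
\begin{proof}
Let $Z=\pi(E)$. By Zariski's main theorem, $E=\pi^{-1}(Z)$ and $\dim Z\leq n-2$. By (F2), the groups $H^{n+j-1}(Z,j)$, $H^{n+j}(Z,j)$ and $H^{n+j}(E,j)$ vanish. The sequence is then part of the Mayer--Vietoris sequence of (F1). If $\pi$ is small, then $H^{n+j-1}(E,j)$ vanishes too. If both varieties are smooth, then $\pi_*\pi^*=\mathrm{id}$ on higher Chow groups, so $\pi^*$ is injective.
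\end{proof}

\begin{defin}
For a normal variety $X$ of dimension $n$, let $N_j(X)$ be the kernel of $T_j(X)\to T_j(Y)$, where $Y\to X$ is a resolution. We call $X$ \emph{good} if $N_j(X)$ is finite for all $j$, and is zero for $j=0$ and for $j\geq n$.
\end{defin}

Any two resolutions are dominated by a third, so Lemma \ref{sequence} shows that $N_j(X)$ does not depend on $Y$. For $\pi$ as in that lemma, a resolution of $X'$ is also one of $X$. This gives an exact sequence
\begin{equation}\label{kernels}
0\to\ker\bigl(T_j(X)\to T_j(X')\bigr)\to N_j(X)\to N_j(X')\to0.
\end{equation}
By (F4), the resolution kills all of $T_j(X)$ when $j<n$. Since $T_j(X)\to T_j(Y)$ is always surjective, Theorem \ref{main} says exactly that varieties of klt type are good.

To pass to $K$-theory we use the motivic cohomology of Elmanto--Morrow. Let $C^p$ be the complex of Zariski sheaves on $X$ given by the cone of
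\[
L\Omega^p_{-/\QQ}\longrightarrow R\Gamma_\cdh(-,\Omega^p_{-/\QQ}),
\]
where $L\Omega^p$ is the $p$-th derived exterior power of the cotangent complex.

\begin{theorem}[Elmanto--Morrow \cite{EM}]\label{em}
For a variety $X$, the spectrum $K(X)$ has a natural complete decreasing filtration $\Fil^jK(X)$, $j\geq0$, with graded pieces $\ZZ(j)^\mot(X)[2j]$. The filtration satisfies Nisnevich descent and is the classical motivic filtration on smooth varieties. It maps to a complete filtration on $KH(X)$ with graded pieces $R\Gamma_\cdh(X,\ZZ(j))[2j]$. Both spectral sequences degenerate rationally. There is a fiber sequence
\[
\ZZ(j)^\mot(X)\to R\Gamma_\cdh(X,\ZZ(j))\to R\Gamma(X,C^{<j})[-1],
\]
where $C^{<j}$ has a finite filtration with graded pieces $C^p[-p]$ for $0\leq p<j$.
\end{theorem}

The next proposition uses only known properties of Du Bois complexes. Shen \cite{She} studies their relation to $K$-regularity in general.

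\begin{proposition}\label{comparison}
Let $X$ be an $n$-dimensional variety with rational singularities. Then
\[
H^a_\mot(X,\ZZ(j))\to H^a(X,j)
\]
is an isomorphism if $j\leq1$ or if $a\geq n+j$.
\end{proposition}
\begin{proof}
The complex $R\Gamma_\cdh(-,\Omega^p_{-/\CC})$ is the Du Bois complex $\DB^p$ \cite{HJ}. Rational singularities are Du Bois \cite{Kov}, so $C^0=0$. This proves the case $j\leq1$. We claim that
\begin{equation}\label{coherent}
H^q(X,C^p)=0\qquad\text{for all }p\text{ and all }q\geq n-1.
\end{equation}
The claim gives $H^b(X,C^{<j})=0$ for $b\geq n+j-2$, and the proposition then follows from Theorem \ref{em}.

A sheaf whose stalks vanish at all points of dimension greater than $r$ has no cohomology above degree $r$ \cite[Lemma 4]{KS}. So (\ref{coherent}) follows if $\cH^b(C^p)_x=0$ whenever the codimension $c$ of $x$ satisfies $c\leq\max(1,b+1)$. The complex $C^p$ vanishes on the smooth locus \cite{CHW}, and $X$ is normal. We may therefore assume $c\geq2$ and $b\geq c-1$. As $L\Omega^p$ lies in degrees at most $0$, the stalk is $H^b_\cdh(\OO_{X,x},\Omega^p_{-/\QQ})$.

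The ring $\OO_{X,x}$ is a local ring of a $c$-dimensional variety $V$ with rational singularities over the field $k=\CC(t_1,\dots,t_{n-c})$. Every $k$-variety is cdh-locally smooth. Hence the cdh sheaf $\Omega^p_{-/\QQ}$ has a finite filtration with graded pieces $\Omega^i_{k/\QQ}\otimes_k\Omega^{p-i}_{-/k}$. After extending scalars to $\bar k\cong\CC$, it remains to prove the following: if $V$ is a complex variety of dimension $c\geq2$ with rational singularities, then $\cH^b\DB^p_V=0$ for all $p$ and all $b\geq c-1$.

For $p=0$ this holds because $V$ is Du Bois. For $p+b>c$ it is Steenbrink's vanishing theorem \cite{Ste}. Only $(p,b)=(1,c-1)$ is left, and we recall the argument of \cite{PSV}. In the analytic topology there is a spectral sequence
\[
E_1^{p,b}=\cH^b\DB^p_V\Longrightarrow\cH^{p+b}(\CC_V).
\]
By the two cases already treated, no nonzero differential enters or leaves the term $E_1^{1,c-1}$. The abutment vanishes in degree $c$, so this term is zero.
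\end{proof}

\section{Blowing down top-degree classes}

We now study the kernel in (\ref{kernels}) when a single divisor is contracted. For a surface, the argument comes down to the fact that the exceptional curve has nonzero self-intersection. In general we intersect the exceptional divisor with curves that lie in its fibers. These curves may meet the singular locus, so we construct them as cohomology classes with supports. We first record a standard fact about zero-cycles.

\begin{lemma}\label{points}
Let $V$ be a smooth variety of positive dimension.
\begin{enumerate}
\item The group $\CH_0(V)$ is generated by the points of any dense open subset.
\item For every integer $N\geq1$, the group $\CH_0(V)/N$ is finite cyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
Any two closed points of $V$ lie on an irreducible curve. For (1), join a given point to a point of the open subset, and move it by a linear equivalence on the normalization of the curve. For (2), the Jacobian of a smooth projective curve is divisible. So the difference of any two points of $V$ is divisible by $N$ in $\CH_0(V)$.
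\end{proof}

\begin{defin}
A projective birational morphism $\pi\colon X'\to X$ of normal varieties is an \emph{elementary contraction} if the following hold.
\begin{enumerate}
\item The exceptional locus is a prime divisor $S$, and $S$ is a normal variety.
\item The divisor $-S$ is $\QQ$-Cartier and $\pi$-ample.
\item The general fiber of $S\to\pi(S)$ is rationally connected.
\end{enumerate}
\end{defin}

\begin{proposition}\label{lifting}
Let $\pi\colon X'\to X$ be an elementary contraction of $n$-dimensional varieties, and let $\tilde S\to S$ be a resolution of its exceptional divisor. There is an integer $N\geq1$ such that the image of the pullback
\[
H^{2n-2}(X',n-1)\longrightarrow H^{2n-2}(\tilde S,n-1)=\CH_0(\tilde S)
\]
contains $N\cdot\CH_0(\tilde S)$.
\end{proposition}
\begin{proof}
Put $Z=\pi(S)$, $e=\dim Z$ and $r=n-1-e$. Then $S=\pi^{-1}(Z)$ as sets, and $r\geq1$. Let $g\colon\tilde S\to Z$ be the induced projective morphism. For a closed point $z\in Z$, write $F_z=\pi^{-1}(z)$ and $\tilde F_z=g^{-1}(z)$.

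Choose a smooth dense open subset $Z^\circ\subset Z$ such that $g$ is smooth over $Z^\circ$ and, for $z\in Z^\circ$, the fiber $F_z$ is rationally connected and $\tilde F_z\to F_z$ is birational. The last condition holds for general $z$ because the exceptional locus of $\tilde S\to S$ meets a general fiber in dimension less than $r$. Thus $\tilde F_z$ is a smooth projective rationally connected variety of dimension $r$, and the degree map identifies $\CH_0(\tilde F_z)$ with $\ZZ$.

Choose $a\geq1$ such that $aS$ is Cartier. Let $L=\OO_{X'}(-aS)$, and let $s$ be the canonical section of $L^{-1}$. Its zero set is $S$. Define
\[
N:=\deg\bigl(c_1(L)^r\cap[\tilde F_z]\bigr),\qquad z\in Z^\circ.
\]
This number is independent of $z$, since $g$ is flat over $Z^\circ$. It is positive, since $L$ is ample on $F_z$.

\medskip
\textit{The class attached to a fiber.} Fix $z\in Z^\circ$. Choose an open neighborhood $U\subset X$ of $z$ with $Z\cap U\subset Z^\circ$, and functions $t_1,\dots,t_e\in\OO(U)$ which cut out the reduced point $z$ on $Z\cap U$. Put $U'=\pi^{-1}(U)$ and view the $t_i$ as sections of $\OO_{U'}$. The common zero set of $s,t_1,\dots,t_e$ in $U'$ is $F_z$. Since $1+(r-1)+e=n-1$, property (F3) gives a class
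\[
\gamma_z:=[s]\cdot c_1(L)^{r-1}\cdot[t_1]\cdots[t_e]\ \in\ H^{2n-2}_{F_z}(U',n-1).
\]
The fiber $F_z$ is closed in $X'$. By excision, $\gamma_z$ defines a class in $H^{2n-2}_{F_z}(X',n-1)$, and hence in $H^{2n-2}(X',n-1)$.

\medskip
\textit{Its restriction.} The pullback of $\gamma_z$ to $\tilde S$ comes from
\[
H^{2n-2}_{\tilde F_z}(\tilde S,n-1)=\CH_0(\tilde F_z).
\]
By excision again, we may compute it on the smooth variety $g^{-1}(Z\cap U)$. There $s$ vanishes identically, so $[s]$ becomes $c_1(L^{-1})=-c_1(L)$. The $t_i$ cut out the smooth subvariety $\tilde F_z$ transversally, so $[t_1]\cdots[t_e]$ becomes its fundamental class. The pullback of $\gamma_z$ is therefore
\[
-c_1(L)^r\cap[\tilde F_z]=-N[v]\ \in\ \CH_0(\tilde F_z),
\]
where $v$ is any closed point of $\tilde F_z$.

So the image contains $N[v]$ for every closed point $v$ of $g^{-1}(Z^\circ)$. These points generate $\CH_0(\tilde S)$ by Lemma \ref{points}.
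\end{proof}

\begin{corollary}\label{descend}
Let $\pi\colon X'\to X$ be an elementary contraction with exceptional divisor $S$. If $X'$ and $S$ are good, then so is $X$.
\end{corollary}
\begin{proof}
Let $n=\dim X$, so $n\geq2$. Let $Q_j$ be the cokernel of
\[
H^{n+j-1}(X',j)\to H^{n+j-1}(S,j)=T_j(S).
\]
By Lemma \ref{sequence} and (\ref{kernels}), there is an exact sequence $0\to Q_j\to N_j(X)\to N_j(X')\to0$. We must show that $Q_j$ is finite, and is zero for $j=0$ and for $j\geq n$.

If $j<n-1$, then $T_j(\tilde S)=0$ by (F4). So $T_j(S)=N_j(S)$, which is finite, and is zero for $j=0$. The same then holds for $Q_j$.

If $j\geq n-1$, then $T_j(S)\cong T_j(\tilde S)$, because $S$ is good of dimension $n-1$. For $j=n-1$, Proposition \ref{lifting} shows that $Q_j$ is a quotient of $\CH_0(\tilde S)/N$. This group is finite by Lemma \ref{points}.

Finally let $j\geq n$. By (F4), the group $T_j(\tilde S)$ is generated by products $\mu\cdot\xi$ with $\mu\in K^M_{j-n+1}(\CC)$ and $\xi\in\CH_0(\tilde S)$. As $j-n+1\geq1$ and $\CC^\times$ is divisible, we can write $\mu=N\mu'$. By Proposition \ref{lifting}, the class $N\xi$ is the pullback of some $\gamma\in H^{2n-2}(X',n-1)$. Then $\mu\cdot\xi$ is the pullback of $\mu'\cdot\gamma$. Hence $Q_j=0$.
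\end{proof}

The minimal model program provides enough elementary contractions. The following proposition is a standard application of \cite{BCHM}. The point is to give every exceptional divisor coefficient $1$, so that adjunction applies to it.

\begin{proposition}\label{mmp}
Let $X$ be a variety of klt type. There are normal varieties, projective and birational over $X$,
\[
Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_l\longrightarrow X,
\]
such that $Y_0$ is smooth, $Y_l\to X$ is small, and each step is of one of two kinds:
\begin{enumerate}
\item $Y_t$ and $Y_{t+1}$ have small projective birational morphisms to a common normal variety;
\item $Y_t\to Y_{t+1}$ is an elementary contraction whose exceptional divisor is of klt type.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\Delta$ with $(X,\Delta)$ klt, and let $f\colon Y_0\to X$ be a log resolution with exceptional prime divisors $E_i$. Put $B=f_*^{-1}\Delta+\sum E_i$. Then $(Y_0,B)$ is dlt, and
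\[
K_{Y_0}+B=f^*(K_X+\Delta)+D,\qquad D=\sum a_iE_i,\quad a_i>0.
\]
For small rational $\epsilon>0$, the pair $(Y_0,B-\epsilon D)$ is klt, and
\[
K_{Y_0}+B-\epsilon D\sim_{\QQ,X}(1-\epsilon)(K_{Y_0}+B).
\]
Every divisor on $Y_0$ is big over $X$. By \cite[Corollary 1.4.2]{BCHM}, we can run a minimal model program over $X$ with scaling for this klt pair, and it terminates. By the last display, it is also a minimal model program for $K_{Y_0}+B$. Write $B_t$ and $D_t$ for the strict transforms on $Y_t$. Each $Y_t$ is $\QQ$-factorial and each $(Y_t,B_t)$ is dlt \cite[Corollary 3.44]{KM}.

At the end, $D_l$ is effective, exceptional and nef over $X$. By the negativity lemma \cite[Lemma 3.39]{KM}, it is zero. So all the $E_i$ have been contracted and $Y_l\to X$ is small.

A flip is a step of the first kind. Let $\pi\colon Y_t\to Y_{t+1}$ be a divisorial contraction. It is extremal and $Y_t$ is $\QQ$-factorial, so its exceptional locus is a prime divisor $S$, and $-S$ is $\pi$-ample. The divisor $S$ is exceptional over $X$. It is therefore the strict transform of some $E_i$ and has coefficient $1$ in $B_t$. For small rational $\delta>0$, put
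\[
B'=S+(1-\delta)(B_t-S).
\]
Then $-(K_{Y_t}+B')$ is still $\pi$-ample, and $(Y_t,B')$ is dlt with $\lfloor B'\rfloor=S$. Hence $(Y_t,B')$ is plt and $S$ is normal \cite[Proposition 5.51]{KM}. By adjunction \cite[Theorem 4.9]{Kol}, we have
\[
(K_{Y_t}+B')|_S\sim_\QQ K_S+\Theta
\]
with $\Theta$ effective and $(S,\Theta)$ klt. So $S$ is of klt type.

The fibers of $S\to\pi(S)$ are fibers of $\pi$, so they are connected. For a general fiber $F$, the pair $(F,\Theta|_F)$ is klt and $-(K_F+\Theta|_F)$ is ample. Such a variety is rationally connected, by Zhang \cite{Zha} or Hacon--M\textsuperscript{c}Kernan \cite{HM}. Thus $\pi$ is an elementary contraction.
\end{proof}

\section{The lowest $K$-groups of klt varieties}

We now carry out the induction, and then draw the consequences for $K$-theory.

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $n$ that every $n$-dimensional variety $X$ of klt type is good. For $n\leq1$, the variety $X$ is smooth and there is nothing to prove.

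For $n\geq2$, take the sequence of Proposition \ref{mmp}. The smooth variety $Y_0$ is good. By Lemma \ref{sequence} and (\ref{kernels}), a small morphism induces isomorphisms on all the groups $N_j$. So a step of the first kind preserves goodness. In a step of the second kind, the exceptional divisor is of klt type and of dimension $n-1$, so it is good by induction. By Corollary \ref{descend}, this step also preserves goodness. Hence $Y_l$ is good. Since $Y_l\to X$ is small, $X$ is good.
\end{proof}

For Theorem \ref{kgroups} we use the following result from the introduction of \cite{BPS}. If $X$ is a projective variety with rational singularities, then
\begin{equation}\label{lowweight}
H^a(X,0)_\QQ=0\quad\text{for }a\geq1,\qquad\qquad H^a(X,1)_\QQ\cong\gr^W_2H^a(X,\QQ)\quad\text{for }a\geq3.
\end{equation}

\begin{proof}[Proof of Theorem \ref{kgroups}]
Let $i\geq n-2$. For every $j\geq0$ we have $j\leq1$ or $i+2j\geq n+j$. So Proposition \ref{comparison} identifies $H^{i+2j}_\mot(X,\ZZ(j))$ with $H^{i+2j}(X,j)$. By (F2), this group vanishes for $j>n-i$. By Theorem \ref{em}, the group $K_{-i}(X)$ has a finite filtration whose graded pieces are subquotients of the groups $H^{i+2j}(X,j)$ with $0\leq j\leq n-i$.

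For $i=n$ the only group is $H^n(X,0)$, which vanishes by Theorem \ref{main}.

For $i=n-1$ the groups are $H^{n-1}(X,0)$ and $H^{n+1}(X,1)$. The second is finite by Theorem \ref{main}. The groups $H^a(-,0)$ of any scheme of finite type over $\CC$ are finitely generated, by resolution of singularities, (F1) and induction on the dimension. So the first is finite by (\ref{lowweight}).

For $i=n-2\geq1$, rational degeneration gives
\[
K_{-n+2}(X)_\QQ\cong KH_{-n+2}(X)_\QQ\cong H^{n-2}(X,0)_\QQ\oplus H^n(X,1)_\QQ\oplus H^{n+2}(X,2)_\QQ.
\]
The last summand vanishes by Theorem \ref{main}, since $2<n$. The other two are given by (\ref{lowweight}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
Let $n=\dim X$. By Proposition \ref{comparison} and Theorem \ref{main}, pullback gives isomorphisms
\begin{equation}\label{zero}
H^{2n}_\mot(X,\ZZ(n))\cong T_n(X)\cong\CH_0(Y).
\end{equation}
By Proposition \ref{comparison} and (F2), the spectrum $\ZZ(j)^\mot(X)[2j]$ is $(j-n)$-connective. The filtration is complete, so $\Fil^{n+1}K(X)$ is $1$-connective. We obtain an edge map
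\[
H^{2n}_\mot(X,\ZZ(n))\cong\pi_0\Fil^nK(X)\longrightarrow K_0(X).
\]

Let $x$ be a closed point of $X_{\mathrm{sm}}$. By excision, the filtration with supports in $x$ is the classical one on $X_{\mathrm{sm}}$. So $H^{2n}_{\mot,x}(X,\ZZ(n))=\ZZ$ is generated by the class of the point, and the edge map with supports sends this class to the generator $[\OO_x]$ of $K_0(X\text{ on }x)$. (Any sign in this identification is the same for all $x$, as one sees by choosing \'etale coordinates.) Under (\ref{zero}), the class of the point becomes $[f^{-1}(x)]$.

Thus there is a homomorphism $\CH_0(Y)\to K_0(X)$ which sends $[f^{-1}(x)]$ to $[\OO_x]$ for every closed point $x\in X_{\mathrm{sm}}$. This proves the first assertion.

The group $\CH_0^{LW}(X)$ is generated by the closed points of $X_{\mathrm{sm}}$. It has a cycle class map to $K_0(X)$ and a pullback map to $\CH_0(Y)$, and the pullback is surjective by Lemma \ref{points}. We have just shown that the cycle class map factors through the pullback. The cycle class map is injective when $X$ is normal and either affine or projective \cite{Lev,Kri,GK}. In these cases the pullback is therefore injective too.
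\end{proof}

As a consequence, the splitting of projective modules of top rank can be tested on a resolution.

\begin{corollary}
Let $X=\Spec A$ be of klt type and of dimension $n\geq2$, with $f\colon Y\to X$ as in Theorem \ref{cycles}. A projective $A$-module $P$ of rank $n$ has a free direct summand of rank one if and only if $c_n(f^*P)=0$ in $\CH_0(Y)$.
\end{corollary}
\begin{proof}
The condition is clearly necessary. Conversely, a general section of $P$ has a finite reduced zero scheme contained in $X_{\mathrm{sm}}$. This zero-cycle represents $c_n(f^*P)$ on $Y$, and its class in $K_0(A)$ is $\sum(-1)^i[\Lambda^iP^\vee]$. If $c_n(f^*P)=0$, then this class vanishes by Theorem \ref{cycles}. By Murthy's theorem \cite{Mur} (see also \cite{Kri}), its vanishing implies that $P$ has a free summand of rank one.
\end{proof}

\begin{rem}
One might hope that the finite groups in Theorem \ref{main} are zero, or that the theorem holds for log canonical singularities. Both hopes fail for surfaces, where the computation goes back to Weibel \cite{Wei01}. If a normal surface $X$ has a resolution $Y$ with smooth exceptional curve $E$, then Lemma \ref{sequence} gives
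\[
T_1(X)=\operatorname{coker}(\Pic Y\to\Pic E).
\]

First let $X$ be a singular Kummer surface, which is of klt type. Then $E$ is a disjoint union of sixteen smooth rational curves, and the class of $E$ is divisible by $2$ in $\Pic Y$. Every line bundle on $Y$ has even total degree on $E$, so $T_1(X)\neq0$.

Next let $X\subset\mathbb{P}^3$ be a quartic surface whose only singularity is an ordinary triple point. This singularity is log canonical. Projection from it shows that $Y$ is rational, so $\Pic Y$ is countable. The curve $E$ is a smooth plane cubic, so $\Pic E$ is uncountable. Hence $T_1(X)$ is uncountable and is not a torsion group.
\end{rem}

\end{document}
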